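\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newenvironment{proofclaim}{\begin{proof}[Proof of the Claim]}{\end{proof}}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\newcommand\cl{{\sf cl}}
\newcommand\RO{\mathcal{RO}}
\newcommand\up{{\uparrow}}

\begin{document}

\title[De Vries extensions and inductive dimensions]{De Vries extensions and the inductive dimensions of compact Hausdorff spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Filippov, for each $m\ge2$ there is a compact Hausdorff space with $\ind=m$ and $\Ind=2m-1$. We show that there is no finite bound for $\Ind$ in terms of $\ind$: whenever $2\le n\le\infty$, there is a first countable compact Hausdorff space with $\dim=1$, $\ind=2$, and $\Ind=n$. This determines all triples $(\dim,\ind,\Ind)$ of compact Hausdorff spaces, completing the answer to a question of Alexandroff. The construction is governed by a compactification of a countable discrete space. As a further application, we determine all pairs of values that the two transfinite inductive dimensions take on compact Hausdorff spaces.
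\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of dimension theory says that the covering dimension $\dim$, the small inductive dimension $\ind$, and the large inductive dimension $\Ind$ agree on compact metrizable spaces (see, e.g., \cite[Ch.~1]{Eng95}). The question of how they are related on arbitrary compact Hausdorff spaces goes back to Alexandroff \cite{Ale36}. Three restrictions have long been known:
\[
\dim\le\ind\le\Ind,\qquad \dim=0\ \Rightarrow\ \Ind=0,\qquad \ind=1\ \Rightarrow\ \Ind=1. \tag{$*$}
\]
Lunc \cite{Lun49} and Lokucievski\u{\i} \cite{Lok49} separated $\dim$ from $\ind$, and Vop\v{e}nka \cite{Vop58} showed that $\ind$ can be arbitrarily large while $\dim=1$. The second inequality turned out to be harder. Filippov \cite{Fil69} found a compact space with $\ind=2$ and $\Ind=3$, and then in \cite{Fil70} gave compact spaces with $\ind=m$ and $\Ind=2m-1$. To our knowledge this is the largest gap obtained for a given finite value of $\ind$, and it has remained open whether every pair $2\le m\le n$ occurs, and whether a compact space with finite $\ind$ must have finite $\Ind$. We refer to \cite{Pas07,Cha19} for accounts of the problem.

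In this article we prove that $(*)$ is the complete list of restrictions. Every triple of values in $\{0,1,2,\dots,\infty\}$ satisfying $(*)$ is realized by a first countable compact Hausdorff space (Corollary~\ref{cor: triples}). In particular, $\ind=2$ is compatible with every value of $\Ind$ from $2$ to $\infty$. We obtain this from a result about the ordinal-valued extensions of $\ind$ and $\Ind$. Set
\[
\theta(\alpha)=
\begin{cases}
1 & \text{if } \alpha=1,\\
\omega\cdot(\alpha-1) & \text{if } 2\le\alpha<\omega,\\
\omega\cdot\alpha & \text{if } \alpha\ge\omega.
\end{cases}
\]
For a positive integer $l$ and ordinals $\alpha,\beta$, we show that a compact Hausdorff space with $\dim=l$, $\ind=\alpha$, and $\Ind=\beta$ exists iff $l\le\alpha\le\beta\le\theta(\alpha)$ (Theorem~\ref{thm: main}).

Part of our construction can be phrased in the language of Bezhanishvili, Morandi, and Olberding \cite{BMO18a,BMO18b}. Building on de Vries duality \cite{deV62}, they encode a compactification $D\to K$ by its de Vries extension $\RO(K)\to\wp(D)$, and they read topological properties off this map and its ideal of compact elements. Here we are concerned with partitions. The dimension $\ind$ only tests the members of a base, while $\Ind$ tests regular open sets that separate two closed sets. When $D$ is discrete, both become subsets of $D$, which can be compared combinatorially modulo the ideal of compact elements. For each $k$ we build a compactification in which every separating element divides some $2k$ sequences with a common limit into two groups of $k$, although a basic element cuts off at most one of these sequences. Now let a compact space $Y$ be a union of $k$ closed pieces of small dimension. Placing the pieces along the sequences yields a space in which basic boundaries are made of single pieces, while every partition between two given closed sets contains all of $Y$. This raises $\Ind$ and keeps $\ind$ bounded. The new space is again a finite union of closed pieces of small dimension, so the step can be repeated.

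Section~2 collects the background on inductive dimensions and de Vries extensions. In Section~3 we construct the compactification just described, whose remainder is an inverse limit of finite graphs. In Section~4 we use it to raise $\Ind$ by one. In Section~5 we iterate this step and show that the resulting examples are the best possible.

Several ingredients have a history. Forcing a partition to be large by letting uncountably many compact spaces converge to a given one is the method of Vop\v{e}nka \cite{Vop58}; see Krzempek \cite{Krz10} for a recent form of it. Spreading these spaces over a Cantor set, as in the Alexandroff duplicate, is a standard way to keep first countability. The failure of the finite sum theorem, on which everything rests, was discovered by Lokucievski\u{\i} \cite{Lok49}. Spaces with $\dim=1$ and prescribed $\ind=\Ind$ are known (see, e.g., \cite{CK10}), as are upper bounds of the type in Theorem~\ref{thm: upper} (see \cite{Lev65,Fed78}); we include proofs of both for completeness. The main new ingredient is Theorem~\ref{thm: split}, which holds for every $k$ with a one-dimensional remainder. It was suggested by Nisan's block sensitivity of Boolean functions \cite{Nis91}, and the majority argument in its proof resembles the correction of functions of low sensitivity in \cite{GNSTW16}. No result from these two papers is used.

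\section{Inductive dimensions and de Vries extensions}

In this preliminary section we fix terminology and record the elementary facts needed later. All compact spaces are assumed to be Hausdorff, and $\partial O$ denotes the boundary of a set $O$.

\subsection{Inductive dimensions}

Let $A,B$ be disjoint closed subsets of a compact space $Z$. A closed set $L$ is a \emph{partition between $A$ and $B$} if $Z\setminus L$ is the union of disjoint open sets $U\supseteq A$ and $V\supseteq B$.

\begin{definition}
Set $\ind\varnothing=\Ind\varnothing=-1$. Let $Z$ be a nonempty compact space and $\alpha$ an ordinal.
\begin{enumerate}
\item $\ind Z\le\alpha$ if between any point and any closed set not containing it there is a partition $L$ with $\ind L<\alpha$.
\item $\Ind Z\le\alpha$ if between any two disjoint closed sets there is a partition $L$ with $\Ind L<\alpha$.
\end{enumerate}
Each dimension is the least such $\alpha$, and is undefined if there is none.
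\end{definition}

These functions are often denoted $\operatorname{trind}$ and $\operatorname{trInd}$. The classical dimensions are obtained by writing $\infty$ whenever the value is not a finite number. The following facts are standard (see \cite{Eng95}), and we use them without further reference.

\begin{lemma}
Let $Z$ be a compact space.
\begin{enumerate}
\item The three dimensions do not increase on passing to a closed subspace, and $\ind Z\le\Ind Z$. If $\ind Z$ is finite, then $\dim Z\le\ind Z$.
\item $\ind Z\le\alpha$ iff $Z$ has a base of open sets $O$ with $\ind\partial O<\alpha$.
\item If $Z$ is a finite union of clopen subspaces, then each dimension of $Z$ is the maximum of its values on these subspaces.
\item The conditions $\dim Z=0$, $\ind Z=0$, and $\Ind Z=0$ are equivalent, and they hold if $Z$ is a finite union of closed subspaces satisfying them.
\item If every connected component of $Z$ has $\dim\le n$, then $\dim Z\le n$.
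\item All three dimensions of $[0,1]^n$ are equal to $n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem: basic}
Let $Y$ be a compact space for which $\Ind Y$ is defined.
\begin{enumerate}
\item If $C$ is compact and zero-dimensional, then $\ind(Y\times C)\le\ind Y$ and $\Ind(Y\times C)\le\Ind Y$.
\item If $\beta\le\Ind Y$, then $Y$ has a closed subspace $F$ with $\Ind F=\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). We use induction on the dimension of $Y$. For $\ind$, note that if $O\subseteq Y$ is open and $C'\subseteq C$ is clopen, then $\partial(O\times C')=\partial O\times C'$. For $\Ind$, let $A,B\subseteq Y\times C$ be disjoint and closed. By compactness, $C$ is a disjoint union of finitely many clopen sets $C_i$ such that $A\cap(Y\times C_i)$ and $B\cap(Y\times C_i)$ have disjoint projections to $Y$. Take a partition $L_i$ between these projections with $\Ind L_i<\Ind Y$. Then $\bigcup_iL_i\times C_i$ is a partition between $A$ and $B$, and it has $\Ind<\Ind Y$ by induction.

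(2). Among the closed subspaces with $\Ind\ge\beta$ choose $F$ with $\Ind F$ least. If $\Ind F>\beta$, then $F$ has two disjoint closed sets such that every partition between them has $\Ind\ge\beta$. One of these partitions has $\Ind<\Ind F$, contrary to the choice of $F$.
\end{proof}

\subsection{Attaching compact spaces}

We use the following familiar way of letting a family of compact spaces converge to a given one.

\begin{definition}
Let $X$ be compact and let $\pi_a:G_a\to X$, $a\in\Lambda$, be continuous maps from compact spaces. Let $G^+=G\cup\{\infty\}$ be the one-point compactification of the topological sum $G$ of the $G_a$, with $\infty$ isolated if $G$ is compact. We write $X[G_a : a\in\Lambda]$, or simply $X[G_a]$, for the closed subspace
\[
(X\times\{\infty\})\cup\{(\pi_a(g),g)\mid a\in\Lambda,\ g\in G_a\}
\]
of $X\times G^+$.
\end{definition}

We identify the compact space $X[G_a]$ with the disjoint union of $X$ and the $G_a$. Each $G_a$ is clopen, and the first projection is a retraction $\pi:X[G_a]\to X$ extending all $\pi_a$. If $X'\subseteq X$ and $G_a'\subseteq\pi_a^{-1}(X')$ are closed, then $X'\cup\bigcup_aG_a'$ is a closed subspace homeomorphic to $X'[G_a']$.

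\begin{lemma}\label{lem: retraction}
Let $r:Z\to R$ be a retraction of a compact space onto a closed subspace. Suppose that $Z\setminus R$ is the union of a family of clopen subsets of $Z$, and let $\mathcal H$ be the set of finite unions of members of this family.
\begin{enumerate}
\item If $Q\subseteq R$ is closed and $U\supseteq Q$ is open in $Z$, then $r^{-1}(Q)\setminus H\subseteq U$ for some $H\in\mathcal H$.
\item If $A,B\subseteq Z$ are disjoint and closed, then $r(A\setminus H)\cap r(B\setminus H)=\varnothing$ for some $H\in\mathcal H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every closed set missing $R$ is contained in a member of $\mathcal H$. For (1), apply this to $r^{-1}(Q)\setminus U$. For (2), choose disjoint open subsets $O\supseteq A\cap R$ and $O'\supseteq B\cap R$ of $R$, and apply it to $(A\setminus r^{-1}(O))\cup(B\setminus r^{-1}(O'))$.
\end{proof}

\begin{lemma}\label{lem: constant}
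Let $Z=X[G_a]$, where each $\pi_a$ is constant, and let $\gamma$ be an ordinal. If $X$ and all $G_a$ have $\ind\le\gamma$, then $\ind Z\le\gamma$. The same holds for $\Ind$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem: retraction} to $\pi$ and the family of the $G_a$. If $O$ is open in $X$, then $\pi^{-1}(O)$ contains or misses each $G_a$. So for $H\in\mathcal H$, the boundary of $\pi^{-1}(O)\setminus H$ lies in the boundary of $O$ in $X$. These sets give neighborhood bases at the points of $X$, and every other point lies in a clopen set $G_a$. This proves the statement for $\ind$.

Next let $A,B\subseteq Z$ be disjoint and closed, and take $H$ as in Lemma~\ref{lem: retraction}(2). Let $L=X\setminus(U\cup V)$ be a partition in $X$ between $\pi(A\setminus H)$ and $\pi(B\setminus H)$ with $\Ind L<\gamma$. The set $\pi^{-1}(L)\setminus X$ is a union of sets $G_a$, so it is open. Adding it to $\pi^{-1}(V)$ shows that $L$ is a partition in $Z\setminus H$ between $A\setminus H$ and $B\setminus H$. Since $\Ind H\le\gamma$, there is a partition $L'$ in $H$ between $A\cap H$ and $B\cap H$ with $\Ind L'<\gamma$. Then $L\cup L'$ is a partition between $A$ and $B$ with $\Ind(L\cup L')<\gamma$.
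\end{proof}

\subsection{De Vries extensions of discrete spaces}

Let $\iota:D\to K$ be a compactification. Its \emph{de Vries extension} is the map $\iota^{-1}:\RO(K)\to\wp(D)$, where $\RO(K)$ is the Boolean algebra of regular open sets, equipped with the proximity given by $U\prec V$ iff $\cl(U)\subseteq V$ (see \cite[Sec.~2]{BMO18b}). We only need the case where $D$ is a discrete dense subspace of $K$. Then $\iota^{-1}$ is a Boolean isomorphism. Writing $\lnot u=D\setminus u$, its inverse is
\[
\zeta(u)=K\setminus\cl(\lnot u).
\]
The ideal of compact elements defined in \cite[Sec.~4]{BMO18b} corresponds to the ideal of finite subsets of $D$. We write $u\subseteq^*w$ if $u\setminus w$ belongs to this ideal.

\section{Split elements of a de Vries extension}

Throughout this section $k\ge1$ is fixed and $q=4k^2$. We construct a compactification of a countable discrete space with one-dimensional remainder, and compare its basic elements with the elements that separate two fixed closed sets. We begin with the remainder. A finite simple graph is identified with its geometric realization, and edges are taken to be closed.

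\begin{definition}
Let $\Gamma_0=[0,1]$ be the graph with one edge. Given $\Gamma_n=(V_n,E_n)$, let $\Gamma_{n+1}$ have the vertex set $V_{n+1}=(V_n\sqcup E_n)\times\{1,\dots,q\}$ and the edges
\[
\{(v,i),(e,j)\},\qquad\text{where } e\in E_n,\ v\text{ is a vertex of }e,\ 1\le i,j\le q.
\]
Such an edge is a \emph{child} of $e$. Map $\Gamma_{n+1}$ onto $\Gamma_n$ by sending $(v,i)$ to $v$, sending $(e,j)$ to the midpoint of $e$, and extending affinely over edges. Let $X$ be the inverse limit of the $\Gamma_n$, with projections $p_n:X\to\Gamma_n$.
\end{definition}

The \emph{height} of a point of $X$ or of $\Gamma_n$ is its image in $[0,1]$. Each child of $e$ is mapped affinely onto one half of $e$. Therefore, the vertices of $\Gamma_n$ are exactly its points with height in $2^{-n}\mathbb Z$. Set
\[
A_0=p_0^{-1}(0),\qquad A_1=p_0^{-1}(1),\qquad S_n=p_n^{-1}(V_n).
\]
Then $S_n\subseteq S_{n+1}$. For $v\in V_n$, let $B_v\subseteq X$ be the preimage under $p_n$ of the open star of $v$, which consists of $v$ and the interiors of the edges at $v$.

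\begin{lemma}\label{lem: X}
$X$ is a connected compact metrizable space, each $S_n$ is zero-dimensional, the sets $B_v$ form a base of $X$, and $\partial B_v\subseteq S_n$ for $v\in V_n$. In particular, $\dim X\le\ind X\le1$.
\end{lemma}

\begin{proof}
Each $\Gamma_n$ is connected by induction, which gives the first statement. Since $p_j(S_n)\subseteq V_j$ for $j\ge n$, the space $S_n$ embeds in a product of finite sets. Give $\Gamma_n$ the path metric in which edges have length $2^{-n}$. The bonding maps do not increase distances, and the open stars cover $\Gamma_n$ and have diameter at most $2^{1-n}$. Thus, the $B_v$ form a base. Finally, the boundary of an open star consists of vertices.
\end{proof}

Let $D$ be the disjoint union of the sets $E_n$. The child relation makes $D$ a finitely branching tree with levels $E_n$. We count an edge among its own ancestors and descendants, and write $\up e$ for the infinite set of descendants of $e$. A \emph{branch} is a sequence $(e_n)_{n\ge0}$ with $e_n\in E_n$ and $e_{n+1}$ a child of $e_n$.

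\begin{definition}
Let $e^1,\dots,e^{2k}$ be edges of $\Gamma_n$.
\begin{enumerate}
\item They are \emph{concurrent} if either they are all equal, or they are pairwise distinct and have a common vertex.
\item They form a \emph{fan} if they are pairwise distinct and their ancestors in $E_j$ are concurrent for each $j\le n$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: fan}
Let $\chi:E_n\to\{0,1\}$ be a coloring in which every edge with a vertex of height $0$ has color $0$ and every edge with a vertex of height $1$ has color $1$. Then some fan in $\Gamma_n$ has $k$ edges of each color.
\end{lemma}

\begin{proof}
For $n=0$ there is no such coloring. Assume that the lemma holds for $n$, and suppose that $\chi:E_{n+1}\to\{0,1\}$ is a counterexample.

Let $e=\{v,w\}\in E_n$. Arrange the children of $e$ in a matrix according to their endpoints, with $2q$ rows indexed by the vertices $(v,i)$ and $(w,i)$, and $q$ columns indexed by the vertices $(e,j)$. Any $2k$ distinct entries of one row, or of one column, have a common vertex and a common parent, so they form a fan. Therefore, in each row and each column some color occurs at most $k-1$ times. As $q\ge2k$, there is only one such color, and we call the other color \emph{dominant}.

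\begin{claim}
There is a color $\chi'(e)$ which is dominant in all but at most $2k-1$ rows of the matrix of $e$.
\end{claim}

\begin{proofclaim}
Otherwise we can form $2k$ disjoint pairs of rows such that the two rows of each pair have different dominant colors. The two rows of a pair differ in at least $q-2(k-1)>q/2$ columns. This gives more than $kq$ differences in total, so in some column at least $k$ of the pairs differ. That column has at least $k$ entries of each color, a contradiction.
\end{proofclaim}

Call a row of the matrix of $e$ \emph{exceptional} if its dominant color is not $\chi'(e)$. If $e$ has a vertex $v$ of height $t\in\{0,1\}$, then all entries of the $q$ rows $(v,i)$ have color $t$. These rows cannot all be exceptional, so $\chi'(e)=t$. Thus, the induction hypothesis applies to $\chi'$, and yields a fan $e^1,\dots,e^{2k}$ in $\Gamma_n$ with $k$ edges of each $\chi'$-color. Let $v$ be its common vertex. Since $2k(2k-1)<q$, there is $i$ such that the row $(v,i)$ is exceptional for none of the $e^s$. For each $s$ choose a child $f^s$ of $e^s$ in this row with $\chi(f^s)=\chi'(e^s)$. The edges $f^s$ are pairwise distinct, have the common vertex $(v,i)$, and their parents form a fan. So they form a fan with $k$ edges of each color, contrary to the choice of $\chi$.
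\end{proof}

We now turn $X$ into the remainder of a compactification of the discrete space $D$. For $d\in E_n$ choose a point $x_d\in X$ of irrational height with $p_n(x_d)\in d$. Then $x_d$ belongs to no $S_j$. Let
\[
K=X[\{d\} : d\in D],
\]
where $d$ is mapped to $x_d$. The space $K=X\cup D$ is compact and metrizable, and an infinite set $N\subseteq D$ converges to $x\in X$ iff $x_d\to x$ as $d$ runs through $N$. For each vertex $v$ define the \emph{basic element}
\[
b_v=\{d\in D\mid x_d\in B_v\}.
\]
If $e\in E_n$ and $d\in\up e$, then $p_n(x_d)$ is an interior point of $e$. So for $v\in V_n$ and $e\in E_n$,
\begin{equation}\label{eq: cone}
\up e\subseteq b_v\ \text{ if } v\in e,\qquad\qquad \up e\subseteq\lnot b_v\ \text{ if } v\notin e.
\end{equation}
In particular, each $b_v$ is infinite. Thus, $D$ is dense in $K$, and we have the de Vries extension $\RO(K)\to\wp(D)$ with its inverse $\zeta$.

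\begin{definition}\label{def: split}
\begin{enumerate}
\item[]
\item A tuple $(N_1,\dots,N_{2k})$ of pairwise disjoint infinite subsets of $D$ is \emph{admissible} if all $N_s$ converge to the same point of $X$, and the following hold for every vertex $v$.
\begin{enumerate}
\item[(A1)] For each $s$, either $N_s\subseteq^*b_v$ or $N_s\subseteq^*\lnot b_v$.
\item[(A2)] The number of $s$ with $N_s\subseteq^*b_v$ is $0$, $1$, or $2k$.
\end{enumerate}
\item An element $u\in\wp(D)$ is \emph{split} if there is an admissible tuple with $N_1,\dots,N_k\subseteq u$ and $N_{k+1},\dots,N_{2k}\subseteq\lnot u$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: branches}
Let $u\subseteq D$, and let $(e_j^s)_j$, $1\le s\le2k$, be branches such that $e_j^1,\dots,e_j^{2k}$ are concurrent for each $j$. Suppose that for each $j$, the set $\up e_j^s\cap u$ is infinite if $s\le k$, and $\up e_j^s\cap\lnot u$ is infinite if $s>k$. Then $u$ is split.
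\end{lemma}

\begin{proof}
Choose pairwise distinct elements $d_j^s\in\up e_j^s$, lying in $u$ for $s\le k$ and in $\lnot u$ for $s>k$. Let $N_s=\{d_j^s\mid j\ge0\}$. Then $N_s\subseteq^*\up e_j^s$ for all $j$. Let $v\in V_j$. By (\ref{eq: cone}), $N_s\subseteq^*b_v$ if $v\in e_j^s$, and $N_s\subseteq^*\lnot b_v$ otherwise. This gives (A1). Since $\Gamma_j$ is a simple graph, $v$ lies on none, one, or all of the concurrent edges $e_j^s$. This gives (A2).

The closed sets $p_j^{-1}(e_j^1\cap\dots\cap e_j^{2k})$ are nonempty and decrease with $j$, so they have a common point $x$. If $x\in B_v$ with $v\in V_j$, then each $e_j^s$ meets the open star of $v$. Hence $v\in e_j^s$, and so $N_s\subseteq^*b_v$. Thus, each $N_s$ converges to $x$.
\end{proof}

\begin{theorem}\label{thm: split}
Let $u\subseteq D$.
\begin{enumerate}
\item If $A_0\subseteq\zeta(u)$ and $A_1\subseteq\zeta(\lnot u)$, then $u$ is split.
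\item If $k=1$ and both $\zeta(u)$ and $\zeta(\lnot u)$ meet $X$, then $u$ is split.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). Call $e\in D$ \emph{mixed} if $\up e\cap u$ and $\up e\cap\lnot u$ are both infinite. Ancestors of mixed edges are mixed. So if there are infinitely many mixed edges, then K\"onig's lemma gives a branch of mixed edges, and Lemma~\ref{lem: branches} applies to $2k$ copies of this branch.

Suppose that there are only finitely many mixed edges. Since $\cl(\lnot u)$ misses $A_0$ and $\cl(u)$ misses $A_1$, compactness gives $\varepsilon>0$ such that $p_0(x_d)\le\varepsilon$ for only finitely many $d\in\lnot u$, and $p_0(x_d)\ge1-\varepsilon$ for only finitely many $d\in u$. Choose $n$ so that $2^{-n}\le\varepsilon$ and $E_n$ contains no mixed edge. For $e\in E_n$, set $\chi(e)=0$ if $\up e\subseteq^*u$ and $\chi(e)=1$ if $\up e\subseteq^*\lnot u$. If $e$ has a vertex of height $0$, then $p_0(x_d)\le\varepsilon$ for all $d\in\up e$, so $\chi(e)=0$. Similarly, $\chi(e)=1$ if $e$ has a vertex of height $1$. By Lemma~\ref{lem: fan}, there is a fan $e_n^1,\dots,e_n^{2k}$ whose first $k$ edges have color $0$ and whose last $k$ edges have color $1$. Let $v_n$ be its common vertex.

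For $j<n$ let $e_j^s$ be the ancestor of $e_n^s$ in $E_j$. For $j\ge n$ define recursively $v_{j+1}=(v_j,1)$ and $e_{j+1}^s=\{v_{j+1},(e_j^s,1)\}$. These branches are concurrent at every level. For $j\ge n$ the infinite set $\up e_j^s$ is contained in $\up e_n^s$, and for $j<n$ it contains $\up e_n^s$. So the hypotheses of Lemma~\ref{lem: branches} hold, and $u$ is split.

(2). The closed sets $X\cap\cl(u)$ and $X\cap\cl(\lnot u)$ cover $X$, and neither is all of $X$. As $X$ is connected, they have a common point $x$. Choose infinite sets $N_1\subseteq u$ and $N_2\subseteq\lnot u$ converging to $x$. There are countably many vertices, so by a diagonal argument we may shrink $N_1$ and $N_2$ to infinite sets satisfying (A1). Condition (A2) is automatic for $k=1$.
\end{proof}

\section{Raising the large inductive dimension}

In this section we use split elements to increase $\Ind$ while keeping $\ind$ under control. Let $Y$ be a nonempty compact space for which $\Ind Y$ is defined, and let $Y_1,\dots,Y_k$ be closed subspaces with union $Y$. Set $Y_{k+s}=Y_s$ for $1\le s\le k$. Let $X$, $D$, and $K$ be constructed as in Section~3 for this $k$, and let $D^+=D\cup\{\infty\}$ be the one-point compactification of $D$.

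Let $\kappa$ be the least infinite cardinal with $|Y|\le2^\kappa$, and let $C=\{0,1\}^\kappa$ be the Cantor cube. We first replace each isolated point of $K$ by a copy of $Y$ and multiply by $C$. That is, we set
\[
P=X[Y\times\{d\} : d\in D]\times C,
\]
where $Y\times\{d\}$ is mapped to $x_d$. The points of $P$ are the pairs $(x,c)\in X\times C$ and the triples $(y,d,c)\in Y\times D\times C$. If an infinite set $N\subseteq D$ converges to $x$ in $K$, then for any $c\in C$ and any choice of $y_d\in Y$,
\begin{equation}\label{eq: limit}
(y_d,d,c)\to(x,c)\quad\text{as $d$ runs through }N.
\end{equation}

A \emph{pattern} is a family $\sigma=(\sigma_d)_{d\in D}$ of locally constant maps $\sigma_d:C\to Y\times\{0,1\}$. Since $C$ has $\kappa$ clopen subsets, there are at most $(2^\kappa)^\omega=2^\kappa$ patterns. So there are at most $2^\kappa$ triples $(\sigma,C',\xi)$ with $\sigma$ a pattern, $C'\subseteq C$ nonempty and clopen, and $\xi<\omega_1$. As each $C'$ has $2^\kappa$ points, by transfinite recursion we can choose a point of $C'$ for each triple, with all chosen points distinct. Therefore, we can assign a pattern $\sigma^c$ to each $c\in C$ in such a way that \emph{every pattern is assigned to uncountably many points of every nonempty clopen subset of $C$}. Write
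\[
\sigma_d^c(c)=(y_d^c,t_d^c)\qquad\text{and}\qquad u^c=\{d\in D\mid t_d^c=0\}.
\]

\begin{definition}\label{def: Z}
Call $c\in C$ \emph{active} if $u^c$ is split. For each active $c$ fix an admissible tuple $(N_1^c,\dots,N_{2k}^c)$ witnessing this, and let $x^c\in X$ be its limit. Define closed subspaces of $Y\times D^+$ by
\[
G_c^s=Y_s\times(N_s^c\cup\{\infty\})\qquad\text{and}\qquad G_c=G_c^1\cup\dots\cup G_c^{2k}.
\]
Define $\pi_c:G_c\to P$ by $\pi_c(y,d)=(y_d^c,d,c)$ and $\pi_c(y,\infty)=(x^c,c)$. This map is continuous by (\ref{eq: limit}). We set
\[
Z=Z(Y_1,\dots,Y_k)=P[G_c : c\text{ is active}],
\]
and let $\pi:Z\to P$ be the retraction.
\end{definition}

Inside $Z$ the sets $G_c$ are pairwise disjoint. For $t\in D^+$, let $G_c(t)$ be the \emph{slice} of $G_c$ consisting of its points with second coordinate $t$. The map $\pi$ is constant on each slice, and $G_c(\infty)$ is a copy of $Y$.

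\begin{lemma}\label{lem: partition}
Let $U_0,U_1$ be disjoint open subsets of $Z$ such that $Z\setminus(U_0\cup U_1)$ contains no homeomorphic copy of $Y$, and let $C'\subseteq C$ be nonempty and clopen. Then there is $c\in C'$ such that $u^c$ is not split and, for all $x\in X$,
\[
(x,c)\in U_0\ \Rightarrow\ x\in\zeta(u^c),\qquad\quad (x,c)\in U_1\ \Rightarrow\ x\in\zeta(\lnot u^c).
\]
\end{lemma}

\begin{proof}
Fix $d\in D$. For each $c\in C$, the copy $Y\times\{d\}\times\{c\}$ of $Y$ meets $U_0\cup U_1$, so there are $y$ and $t$ with $(y,d,c)\in U_t$. The same $y$ and $t$ work on a clopen neighborhood of $c$. By compactness of $C$, there is a locally constant map $\sigma_d:C\to Y\times\{0,1\}$ such that, for $t=0,1$, the closed set
\[
Q_{d,t}=\{(y,d,c)\in P\mid\sigma_d(c)=(y,t)\}
\]
is contained in $U_t$. By Lemma~\ref{lem: retraction}(1), for each $d$ and $t$ we have
\begin{equation}\label{eq: follow}
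G_c\cap\pi^{-1}(Q_{d,t})\subseteq U_t
\end{equation}
for all but finitely many active $c$. There are countably many pairs $(d,t)$, and the pattern $\sigma=(\sigma_d)$ is assigned to uncountably many points of $C'$. So we may choose $c\in C'$ such that $\sigma^c=\sigma$ and, in case $c$ is active, (\ref{eq: follow}) holds for all $d$ and $t$. Then
\begin{equation}\label{eq: sides}
(y_d^c,d,c)\in Q_{d,0}\ \text{ for } d\in u^c,\qquad (y_d^c,d,c)\in Q_{d,1}\ \text{ for } d\in\lnot u^c.
\end{equation}

If $x\in X\setminus\zeta(u^c)$, then some infinite subset of $\lnot u^c$ converges to $x$. By (\ref{eq: limit}) and (\ref{eq: sides}), $(x,c)\in\cl(U_1)$, so $(x,c)\notin U_0$. This proves the first implication, and the second is symmetric.

Suppose that $u^c$ is split, so $c$ is active. Let $s\le k$. By (\ref{eq: follow}) and (\ref{eq: sides}), the subset $Y_s\times N_s^c$ of $G_c$ lies in $U_0$, and the subset $Y_s\times N_{k+s}^c$ lies in $U_1$. Hence $Y_s\times\{\infty\}\subseteq\cl(U_0)\cap\cl(U_1)$. Since $Y_1,\dots,Y_k$ cover $Y$, the copy $G_c(\infty)$ of $Y$ misses $U_0\cup U_1$, a contradiction.
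\end{proof}

For the upper bounds we view $Z$ as lying over its closed subspace $R=X\times C$. Let $r:Z\to R$ be $\pi$ followed by the retraction of $P$ onto $R$ that sends $(y,d,c)$ to $(x_d,c)$. Let $\varphi:Z\to X$ be the first coordinate of $r$, and for $d\in D$ let
\[
Z_d=\pi^{-1}(Y\times\{d\}\times C).
\]
Then $Z$ is the disjoint union of $R$, the sets $Z_d$, and the sets $G_c(\infty)$. The map $\varphi$ takes the value $x_d$ on $Z_d$ and the value $x^c$ on $G_c(\infty)$. Since no $x_d$ lies in $S_n$, we have
\begin{align}
Z_d&=(Y\times\{d\}\times C)[G_c(d) : c\text{ is active}],\label{eq: Zd}\\
\varphi^{-1}(S_n)&=(S_n\times C)[G_c(\infty) : c\text{ is active and }x^c\in S_n],\label{eq: Sn}
\end{align}
and in both formulas the attaching maps are constant.

We call the sets $Z_d$ and $G_c$ \emph{blocks}. They are clopen and their union is $Z\setminus R$, so Lemma~\ref{lem: retraction} applies to $r$ and the family of blocks.

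\begin{lemma}\label{lem: blocks}
Each block has $\ind\le\ind Y$ and $\Ind\le\Ind Y$. Moreover, $\Ind\varphi^{-1}(S_n)\le\Ind Y$ for each $n$.
\end{lemma}

\begin{proof}
For $G_c\subseteq Y\times D^+$ use Lemma~\ref{lem: basic}(1). For $Z_d$ and $\varphi^{-1}(S_n)$ apply Lemmas~\ref{lem: basic}(1) and~\ref{lem: constant} to (\ref{eq: Zd}) and (\ref{eq: Sn}), noting that $S_n\times C$ is zero-dimensional.
\end{proof}

\begin{theorem}\label{thm: Ind}
Let $Z=Z(Y_1,\dots,Y_k)$.
\begin{enumerate}
\item $\Ind Z=\Ind Y+1$.
\item If $k=1$, then $\ind Z\ge\ind Y+1$.
\item If $\dim Y\le1$, then $\dim Z\le1$.
\item If $Y$ is first countable, then so is $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). Suppose that a partition between $A_0\times C$ and $A_1\times C$ contains no copy of $Y$. Then Lemma~\ref{lem: partition} yields $c$ such that $A_0\subseteq\zeta(u^c)$, $A_1\subseteq\zeta(\lnot u^c)$, and $u^c$ is not split. This contradicts Theorem~\ref{thm: split}(1). So every such partition contains a copy of $Y$, and $\Ind Z\le\Ind Y$ fails.

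Now let $A,B\subseteq Z$ be disjoint and closed. By Lemma~\ref{lem: retraction}(2), there is a finite union $H$ of blocks such that the compact sets $r(A\setminus H)$ and $r(B\setminus H)$ are disjoint. Cover the first by finitely many sets $B_v\times C'$, with $C'$ clopen, whose closures miss the second, and let $O$ be their union. By Lemma~\ref{lem: X}, the boundary $\partial O$ of $O$ in $R$ lies in $S_n\times C$ for some $n$. Then $L=r^{-1}(\partial O)\setminus H$ is a partition in $Z\setminus H$ between $A\setminus H$ and $B\setminus H$, and $L\subseteq\varphi^{-1}(S_n)$. Let $L'$ be any partition in $H$ between $A\cap H$ and $B\cap H$. Then $L\cup L'$ is a partition between $A$ and $B$, and $\Ind(L\cup L')\le\Ind Y$ by Lemma~\ref{lem: blocks}. Thus, $\Ind Z\le\Ind Y+1$.

(2). Choose distinct $x,x'\in X$ and any $c_0\in C$. Let $L=Z\setminus(U_0\cup U_1)$ be a partition with $(x,c_0)\in U_0$ and $(x',c_0)\in U_1$. There is a clopen neighborhood $C'$ of $c_0$ with $\{x\}\times C'\subseteq U_0$ and $\{x'\}\times C'\subseteq U_1$. By Lemma~\ref{lem: partition} and Theorem~\ref{thm: split}(2), $L$ contains a copy of $Y$. Therefore, $\ind Z>\ind Y$.

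(3). Since blocks are clopen, a component of $Z$ lies in $R$ or in a block. Hence it lies in a set $X\times\{c\}$, in a set $Y\times\{d\}\times\{c\}$, or in a slice. Each of these has $\dim\le1$.

(4). By Arhangel'ski\u{\i}'s theorem, a first countable compact space has at most $2^\omega$ points (see \cite[Sec.~3.1]{Eng89}), so $\kappa=\omega$. It is enough to see that points of $Z$ are $G_\delta$-sets. This is clear for points of the open sets $G_c\subseteq Y\times D^+$. As $D$ is countable, $P$ is first countable. So if $p\in P$ has last coordinate $c$, then $\pi^{-1}(p)$ is a $G_\delta$-set. It equals $\{p\}$ if $c$ is not active, and $\{p\}=\pi^{-1}(p)\setminus G_c$ otherwise.
\end{proof}

So far we have not needed conditions (A1) and (A2) in this section. They are what keeps $\ind$ from growing.

\begin{theorem}\label{thm: ind}
Let $\alpha\ge1$, and suppose that $\ind Y\le\alpha+1$ and $\ind Y_s\le\alpha$ for each $s$. Let $Z=Z(Y_1,\dots,Y_k)$.
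\begin{enumerate}
\item $\ind Z\le\alpha+1$.
\item $Z$ is the union of $2k^2$ closed subspaces with $\ind\le\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). By Lemma~\ref{lem: blocks}, we only need to consider the points of $R$. For $v\in V_n$ set
\[
W_v=\varphi^{-1}(B_v)\cup\bigcup\{G_c(\infty)\mid c\text{ is active and }N_s^c\subseteq^*b_v\text{ for all }s\}.
\]
If $N_s^c\subseteq^*b_v$ for some $s$, then $x^c\in\cl(B_v)$. Therefore,
\begin{equation}\label{eq: between}
\varphi^{-1}(B_v)\subseteq W_v\subseteq\varphi^{-1}(\cl(B_v)).
\end{equation}
Let $c$ be active. A slice $G_c(d)$ lies in $W_v$ if $d\in b_v$, and misses $W_v$ otherwise. Also, $x^c\in B_v$ implies $N_s^c\subseteq^*b_v$ for all $s$. So by (A1) and (A2), one of the following three cases occurs.
\begin{enumerate}
\item[(a)] $N_s^c\subseteq^*b_v$ for all $s$. Then $G_c\setminus W_v$ is a finite union of slices $G_c(d)$ with $d\in D$, so $W_v\cap G_c$ is clopen.
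\item[(b)] $N_s^c\subseteq^*\lnot b_v$ for all $s$. Then $W_v\cap G_c$ is a finite union of such slices, so it is clopen.
\item[(c)] $N_s^c\subseteq^*b_v$ for one index $s=s(c)$, and $N_s^c\subseteq^*\lnot b_v$ for all others. Then $W_v\cap G_c$ differs from $Y_{s(c)}\times N_{s(c)}^c$ by finitely many such slices. So it is open, and its boundary is $Y_{s(c)}\times\{\infty\}$.
\end{enumerate}
It follows that $W_v$ is open. By (\ref{eq: between}), $\partial W_v\subseteq\varphi^{-1}(\partial B_v)\subseteq\varphi^{-1}(S_n)$. So by (\ref{eq: Sn}), $\partial W_v$ is a closed subspace of $(S_n\times C)[Y_{s(c)}\times\{\infty\}]$, where $c$ ranges over the active points in case (c). Lemma~\ref{lem: constant} gives $\ind\partial W_v\le\alpha$.

Let $z\in R$ and let $U$ be an open neighborhood of $z$ in $Z$. Choose $v$ and a clopen $C'\subseteq C$ with $z\in B_v\times C'$ and $\cl(B_v)\times C'\subseteq U$. By Lemma~\ref{lem: retraction}(1) and (\ref{eq: between}), there is a finite union $H$ of blocks such that
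\[
z\in(W_v\cap r^{-1}(X\times C'))\setminus H\subseteq U.
\]
This set is the intersection of $W_v$ with a clopen set, so it is open and its boundary lies in $\partial W_v$. Thus, $\ind Z\le\alpha+1$.

(2). For $1\le i\le k$, the sets $P^i=R\cup(Y_i\times D\times C)$ are closed and cover $P$. For $1\le s\le2k$, the sets $P\cup\bigcup_cG_c^s$ are closed and cover $Z$. Therefore, the $2k^2$ closed sets
\[
F^{i,s}=\pi^{-1}(P^i)\cap\Big(P\cup\bigcup_cG_c^s\Big)
\]
cover $Z$. Fix $i,s$ and write $F=F^{i,s}$. The set $F\cap G_c$ is closed in $Y_s\times D^+$. The set $F\cap Z_d$ is obtained from $Y_i\times\{d\}\times C$ by attaching copies of $Y_s$ along constant maps. By Lemmas~\ref{lem: basic}(1) and~\ref{lem: constant}, both have $\ind\le\alpha$. It remains to consider the points of $R$. For $v\in V_n$ set
\[
W_v'=F\cap\Big(\varphi^{-1}(B_v)\cup\bigcup\{G_c(\infty)\mid c\text{ is active and }N_s^c\subseteq^*b_v\}\Big).
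\]
As before, $F\cap\varphi^{-1}(B_v)\subseteq W_v'\subseteq\varphi^{-1}(\cl(B_v))$. Let $c$ be active. If $N_s^c\subseteq^*b_v$, then $W_v'\cap G_c$ is obtained from $F\cap G_c$ by removing finitely many slices $G_c(d)$ with $d\in D$. Otherwise $N_s^c\subseteq^*\lnot b_v$ by (A1), so $x^c\notin B_v$, and $W_v'\cap G_c$ is a finite union of such slices. In both cases $W_v'\cap G_c$ is clopen in $F$. Hence $W_v'$ is open in $F$, and its boundary in $F$ lies in $\varphi^{-1}(S_n)$ and misses every $G_c$. By (\ref{eq: Sn}), this boundary lies in the zero-dimensional space $S_n\times C$. Intersecting the sets $W_v'$ with clopen sets as in (1), we obtain neighborhood bases in $F$ at the points of $R$ whose boundaries have $\ind\le0<\alpha$. Thus, $\ind F\le\alpha$.
\end{proof}

\section{The dimensions of compact Hausdorff spaces}

In this section we determine the possible values of the three dimensions. The conclusion of Theorem~\ref{thm: ind} reproduces its hypothesis, so the construction of Section~4 can be iterated.

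\begin{lemma}\label{lem: iterate}
Let $\alpha\ge1$ and let $Y$ be a nonempty compact space with $\dim Y\le1$, $\ind Y\le\alpha$, and $\Ind Y=\beta$. For each $n<\omega$ there is a compact space $Y^{(n)}$ with
\[
\dim Y^{(n)}\le1,\qquad\ind Y^{(n)}\le\alpha+1,\qquad\Ind Y^{(n)}=\beta+n.
\]
If $Y$ is first countable, then so is $Y^{(n)}$.
\end{lemma}

\begin{proof}
We construct $Y^{(n)}$ together with a finite closed cover by subspaces with $\ind\le\alpha$. Let $Y^{(0)}=Y$, covered by itself. If $Y_1,\dots,Y_k$ is the cover of $Y^{(n)}$, let $Y^{(n+1)}=Z(Y_1,\dots,Y_k)$. Theorems~\ref{thm: Ind} and~\ref{thm: ind} give the required properties and the next cover.
\end{proof}

\begin{example}
Take $Y=[0,1]$ and $\alpha=1$. For each finite $n\ge2$, the space $Y^{(n-1)}$ is compact and first countable, with $\dim\le1$, $\ind\le2$, and $\Ind=n$. By $(*)$, the first two inequalities are equalities. By Lemma~\ref{lem: constant}, the one-point compactification of the topological sum of these spaces has $\ind=2$ and $\Ind=\omega$.
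\end{example}

We next show that the iteration cannot be improved. The function $\theta$ from the introduction is increasing, and it satisfies
\[
\theta(1)=1,\qquad\theta(\alpha+1)=\theta(\alpha)+\omega\ \text{ for }\alpha\ge1,\qquad\theta(\lambda)=\sup_{1\le\alpha<\lambda}\theta(\alpha)\ \text{ for limit }\lambda.
\]

\begin{theorem}\label{thm: upper}
If $Z$ is compact and $\ind Z\le\alpha$, where $\alpha\ge1$, then $\Ind Z\le\theta(\alpha)$.
\end{theorem}

\begin{proof}
Let $\mathcal U_\alpha$ be the class of compact spaces that are finite unions of closed subspaces with $\ind<\alpha$. It is closed under taking closed subspaces. In a compact space with $\ind\le\alpha$, any disjoint closed sets $A,B$ have a partition in $\mathcal U_\alpha$. Indeed, cover $A$ by finitely many open sets whose closures miss $B$ and whose boundaries have $\ind<\alpha$, and take the boundary of their union. So it suffices to show that each member of $\mathcal U_\alpha$ has $\Ind<\theta(\alpha)$.

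We use induction on $\alpha$. Members of $\mathcal U_1$ have $\Ind\le0$, and for limit $\lambda$ the class $\mathcal U_\lambda$ is the union of the earlier classes. Assume the statement for $\alpha$. To obtain it for $\alpha+1$, we show by induction on $n$ that if a compact space $F$ is the union of closed sets $F_0,F_1,\dots,F_n$, with $F_0\in\mathcal U_\alpha$ and $\ind F_i\le\alpha$ for $i\ge1$, then $\Ind F\le\theta(\alpha)+n$.

The case $n=0$ holds by assumption. Let $n\ge1$ and let $A,B\subseteq F$ be disjoint and closed. Choose open sets $O\supseteq A$ and $O'\supseteq B$ with disjoint closures. In $F_n$ there are disjoint relatively open sets $U\supseteq F_n\cap\cl(O)$ and $V\supseteq F_n\cap\cl(O')$ with $L=F_n\setminus(U\cup V)\in\mathcal U_\alpha$. Let $F'=F_0\cup\dots\cup F_{n-1}$. Since $F\setminus F'$ is open and contained in $F_n$, the sets $O\cup(U\setminus F')$ and $O'\cup(V\setminus F')$ are open in $F$. They are disjoint, so the complement of their union is a partition between $A$ and $B$. It is contained in $(L\cup F_0)\cup F_1\cup\dots\cup F_{n-1}$, and hence has $\Ind\le\theta(\alpha)+(n-1)$. This completes both inductions.
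\end{proof}

\begin{lemma}\label{lem: extremes}
For each ordinal $\alpha\ge1$ there are compact spaces $T_\alpha$ and $M_\alpha$ with $\dim\le1$ such that
\[
\ind T_\alpha=\Ind T_\alpha=\alpha,\qquad\ind M_\alpha\le\alpha,\qquad\Ind M_\alpha=\theta(\alpha).
\]
If $\alpha$ is countable, then both spaces are first countable.
\end{lemma}

\begin{proof}
For a family of nonempty compact spaces, consider the one-point compactification of their topological sum. By Lemma~\ref{lem: constant}, applied with $X$ a single point, its $\ind$ and $\Ind$ are the suprema of those of the summands. Looking at components shows that it has $\dim\le1$ if all summands do. It is first countable if the family is countable and consists of first countable spaces.

Let $T_1=M_1=[0,1]$. For limit $\lambda$, obtain $T_\lambda$ and $M_\lambda$ by applying this operation to the earlier spaces $T_\alpha$ and $M_\alpha$, respectively. Let $T_{\alpha+1}=Z(T_\alpha)$, with $k=1$. By Theorem~\ref{thm: Ind}, $\alpha+1\le\ind T_{\alpha+1}\le\Ind T_{\alpha+1}=\alpha+1$, and the other two properties are preserved. Finally, let $M_{\alpha+1}$ be the one-point compactification of the sum of the spaces $M_\alpha^{(n)}$, $n<\omega$, given by Lemma~\ref{lem: iterate}. Then $\ind M_{\alpha+1}\le\alpha+1$ and $\Ind M_{\alpha+1}=\theta(\alpha)+\omega=\theta(\alpha+1)$.
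\end{proof}

\begin{theorem}\label{thm: main}
For a positive integer $l$ and ordinals $\alpha,\beta$, the following are equivalent.
\begin{enumerate}
\item There is a compact Hausdorff space $Z$ with $\dim Z=l$, $\ind Z=\alpha$, and $\Ind Z=\beta$.
\item $l\le\alpha\le\beta\le\theta(\alpha)$.
\end{enumerate}
If these hold and $\alpha$ is countable, then $Z$ can be chosen first countable.
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). The first two inequalities are standard, and the last is Theorem~\ref{thm: upper}.

(2)$\Rightarrow$(1). By Lemmas~\ref{lem: extremes} and~\ref{lem: basic}(2), $M_\alpha$ has a closed subspace $F$ with $\Ind F=\beta$. It satisfies $\dim F\le1$ and $\ind F\le\alpha$. Let $Z$ be the topological sum of $[0,1]^l$, $T_\alpha$, and $F$. Taking maxima gives $\dim Z=l$, $\ind Z=\alpha$, and $\Ind Z=\beta$. If $\alpha$ is countable, then all three summands are first countable.
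\end{proof}

We conclude by returning to the classical dimensions, whose values on nonempty spaces lie in $\{0,1,2,\dots,\infty\}$.

\begin{corollary}\label{cor: triples}
For $l,m,n\in\{0,1,2,\dots,\infty\}$, the following are equivalent.
\begin{enumerate}
\item Some compact Hausdorff space has $\dim=l$, $\ind=m$, and $\Ind=n$.
\item Some first countable compact Hausdorff space has these dimensions.
\item Either $l=m=n\le1$, or $1\le l\le m\le n$ and $m\ge2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (2)$\Rightarrow$(1) is clear, and (1)$\Rightarrow$(3) is a restatement of $(*)$. Assume (3). If $l=m=n$, take a point, a finite-dimensional cube, or the Hilbert cube. Otherwise $1\le l<\infty$ and $m\ge2$. Let $\alpha$ and $\beta$ be obtained from $m$ and $n$ by replacing $\infty$ with $\omega$. Then $l\le\alpha\le\beta\le\omega\le\theta(\alpha)$, and (2) follows from Theorem~\ref{thm: main}.
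\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale36}
P.~Alexandroff, \emph{Einige Problemstellungen in der mengentheoretischen Topologie}, Mat. Sbornik \textbf{1(43)} (1936), 619--634.

\bibitem{BMO18a}
G.~Bezhanishvili, P.~J. Morandi, and B.~Olberding, \emph{De Vries duality for compactifications and completely regular spaces}, arXiv:1804.03210, 2018.

\bibitem{BMO18b}
G.~Bezhanishvili, P.~J. Morandi, and B.~Olberding, \emph{De Vries duality for normal spaces and locally compact Hausdorff spaces}, arXiv preprint, April 2018.

\bibitem{Cha19}
M.~G. Charalambous, \emph{Dimension theory. A selection of theorems and counterexamples}, Atlantis Studies in Mathematics, vol.~7, Springer, Cham, 2019.

\bibitem{CK10}
M.~G. Charalambous and J.~Krzempek, \emph{On Dimensionsgrad, resolutions, and chainable continua}, Fund. Math. \textbf{209} (2010), 243--265.

\bibitem{deV62}
H.~de~Vries, \emph{Compact spaces and compactifications. An algebraic approach}, Ph.D. thesis, University of Amsterdam, 1962.

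\bibitem{Eng89}
R.~Engelking, \emph{General topology}, second ed., Heldermann Verlag, Berlin, 1989.

\bibitem{Eng95}
R.~Engelking, \emph{Theory of dimensions, finite and infinite}, Heldermann Verlag, Lemgo, 1995.

\bibitem{Fed78}
V.~V. Fedorchuk, \emph{Infinite-dimensional compact Hausdorff spaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{42} (1978), 1162--1178 (Russian).

\bibitem{Fil69}
V.~V. Filippov, \emph{A bicompactum with noncoinciding inductive dimensions}, Dokl. Akad. Nauk SSSR \textbf{184} (1969), 1050--1053 (Russian).

\bibitem{Fil70}
V.~V. Filippov, \emph{On bicompacta with noncoinciding inductive dimensions}, Dokl. Akad. Nauk SSSR \textbf{192} (1970), 289--292 (Russian).

\bibitem{GNSTW16}
P.~Gopalan, N.~Nisan, R.~A. Servedio, K.~Talwar, and A.~Wigderson, \emph{Smooth Boolean functions are easy: efficient algorithms for low-sensitivity functions}, Proceedings of ITCS 2016, ACM, 2016, pp.~59--70.

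\bibitem{Krz10}
J.~Krzempek, \emph{Components and inductive dimensions of compact spaces}, Czechoslovak Math. J. \textbf{60} (2010), 445--456.

\bibitem{Lev65}
B.~T. Levshenko, \emph{Spaces of transfinite dimensionality}, Mat. Sbornik \textbf{67(109)} (1965), 255--266 (Russian).

\bibitem{Lok49}
O.~V. Lokucievski\u{\i}, \emph{On the dimension of bicompacta}, Dokl. Akad. Nauk SSSR \textbf{67} (1949), 217--219 (Russian).

\bibitem{Lun49}
A.~L. Lunc, \emph{A bicompactum whose inductive dimension is greater than its dimension defined by means of coverings}, Dokl. Akad. Nauk SSSR \textbf{66} (1949), 801--803 (Russian).

\bibitem{Nis91}
N.~Nisan, \emph{CREW PRAMs and decision trees}, SIAM J. Comput. \textbf{20} (1991), 999--1007.

\bibitem{Pas07}
B.~A. Pasynkov, \emph{Some problems in the dimension theory of compacta}, Open Problems in Topology II (E.~Pearl, ed.), Elsevier, Amsterdam, 2007.

\bibitem{Vop58}
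P.~Vop\v{e}nka, \emph{On the dimension of compact spaces}, Czechoslovak Math. J. \textbf{8(83)} (1958), 319--327 (Russian).

\end{thebibliography}
\end{document}
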